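\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sS}{\mathcal S}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title[Length spectrum rigidity and Sunada twists]{Length spectrum rigidity and Sunada twists in complex dynamics}
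\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ji and Xie proved that the length spectrum determines a rational map up to finitely many choices, unless the map is a flexible Latt\`es map. We identify where the choices come from. If a non-exceptional map $f$ and a map $g$ have the same length spectrum, then $g$ or $\overline g$ is obtained from $f$ by elementary transformations and at most one twist by an automorphism of order $2$ or $3$. It suffices to know the periods up to a bound depending only on the degree. This proves the Ji--Xie conjecture that the length spectrum is generically injective up to complex conjugation, and answers their question on uniform bounds.

Both orders of twist are necessary, as we show by examples of degree $11$. These examples solve a problem of Pakovich and disprove two further conjectures of Ji and Xie.
\end{abstract}

\maketitle
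\tableofcontents

\section{Introduction}

\subsection{Multiplier spectrum and length spectrum}
Let $\Rat_d(\C)$ be the space of rational maps of degree $d\geq2$. For $f\in\Rat_d(\C)$, write $s_n(f)$ for the multiset of multipliers of the $d^n+1$ fixed points of $f^n$, and $L_n(f)$ for the multiset of their absolute values. The sequences $s(f)=(s_n(f))_n$ and $L(f)=(L_n(f))_n$ are the \emph{multiplier spectrum} and the \emph{length spectrum}. We call $f$ \emph{exceptional} if it is a Latt\`es map, or is conjugate to $z^{\pm d}$ or to $\pm T_d$. Here $T_j(z+z^{-1})=z^j+z^{-j}$.

Outside the flexible Latt\`es locus, $s(f)$ leaves only finitely many possibilities for the conjugacy class of $f$, by McMullen \cite{McM87}. Ji and Xie proved the same for $L(f)$ \cite[Theorem 1.5]{JX23}. They later showed that $s$ is generically injective on moduli space \cite{JX25}, and Zhang \cite{Zha26a} showed that periods one and two suffice for this.

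There are two evident ways to keep $L(f)$ unchanged. One is to replace $f$ by its complex conjugate $\overline f$. The other is an \emph{elementary transformation} $U\circ V\mapsto V\circ U$, which even preserves $s(f)$ \cite[Lemma 3.1]{Pak19}. Two maps are \emph{equivalent}, written $f\sim g$, if they are joined by a chain of elementary transformations. Factors of degree one are allowed, so conjugate maps are equivalent. The following statements have been proposed.
\begin{itemize}
\item[(A)] Non-Latt\`es maps with the same multiplier spectrum are equivalent (\cite[Problem 3.1]{Pak19}, \cite[Conjecture 1.7]{JX25}).
\item[(B)] If $f,g$ are not Latt\`es and $L(f)=L(g)$, then $s(f)$ equals $s(g)$ or $s(\overline g)$ \cite[Conjecture 1.10]{JX25}.
\item[(C)] For $f$ outside a proper Zariski closed set defined over $\mathbb R$, the equality $L(f)=L(g)$ forces $g$ to be conjugate to $f$ or $\overline f$ \cite[Conjecture 1.9]{JX25}.
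\item[(D)] The finiteness theorem for $L$ is uniform, both in the number of periods used and in the number of choices \cite[Question 1.6]{JX23}.
\end{itemize}
We prove (C) and (D), disprove (A) and (B), and prove a corrected form of the latter two.

\subsection{Rigidity of the length spectrum}
Let $H\subset\PGL_2(\C)$ be a finite group with quotient map $\theta:\P^1\to\P^1$. Suppose that a rational map $F$ satisfies
\begin{equation}\label{eqquot}
F\circ\gamma=\alpha(\gamma)\circ F\quad(\gamma\in H)
\end{equation}
for an automorphism $\alpha$ of $H$. We write $F/H$ for the map $f$ with $f\circ\theta=\theta\circ F$. A non-exceptional map is a \emph{generalized Latt\`es map} in the sense of Pakovich \cite{Pak20a} exactly when it has this form with $H\neq1$.

\begin{thm}\label{thmmain}
For every $d\geq2$ there is an integer $N$ with the following property. Let $f,g\in\Rat_d(\C)$, with $f$ non-exceptional, and assume that $L_n(f)=L_n(g)$ for $n\leq N$. Then there are a map $f'\sim f$ and a M\"obius transformation $\iota$ of order $1$, $2$ or $3$ commuting with $f'$, such that
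$$g\sim\iota\circ f'\qquad\text{or}\qquad\overline g\sim\iota\circ f'.$$
If $f$ is a polynomial, or is not a generalized Latt\`es map, one can take $\iota=\id$.

If $s_n(f)=s_n(g)$ for $n\leq N$, all this holds with the first alternative.
\end{thm}

In particular $f^k$ is equivalent to $g^k$ or $\overline g^k$ for some $k\leq3$. For non-exceptional polynomials, and for maps that are not generalized Latt\`es, we obtain an exact description: $L(f)=L(g)$ if and only if $f\sim g$ or $f\sim\overline g$.

Call $f$ \emph{indecomposable} if it is not a composition of two maps of degree at least $2$. The next two corollaries give (C) and (D).

\begin{cor}\label{corgeneric}
Let $f\in\Rat_d(\C)$ be non-exceptional and indecomposable, with $d+1$ pairwise distinct fixed point multipliers. If $L_n(f)=L_n(g)$ for $n\leq N$, then $g$ is conjugate to $f$ or $\overline f$. The hypotheses on $f$ hold outside a proper Zariski closed subset of moduli space defined over $\Q$.
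\end{cor}

\begin{cor}\label{coruniform}
There is $N'=N'(d)$ such that, for every $f\in\Rat_d(\C)$, the maps $g$ which are not flexible Latt\`es and satisfy $L_n(g)=L_n(f)$ for $n\leq N'$ form at most $N'$ conjugacy classes.
\end{cor}

Some related results should be mentioned. Marked length spectrum rigidity, where a conjugacy between the Julia sets is given in advance, is proved in \cite{JX23}. For certain polynomials with disconnected Julia sets, Ji, Xie and Zhang \cite{JXZ26} deduce from equality of Lyapunov exponents that $f$ is intertwined with $g$ or $\overline g$ (see Section \ref{secequi} for this notion). Exceptional maps are characterized by arithmetic properties of their multipliers or lengths in \cite{JX23,Hug23,JXZ23,Zha26b}.

\subsection{Sunada twists}
Neither order of twist can be removed from Theorem \ref{thmmain}.

\begin{thm}\label{thmexamples}
\begin{enumerate}
\item[(i)] There are non-exceptional $f,g\in\Rat_{11}(\C)$ with $s(f)=s(g)$ such that $f$ is equivalent neither to $g$ nor to $\overline g$. For this pair, $\iota$ must have order $3$.
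\item[(ii)] The non-exceptional maps
$$f=\frac{9T_{11}+25T_5+30T_3}{15T_8+34}\qquad\text{and}\qquad g=-f=\overline g$$
satisfy $L(f)=L(g)$, but $s_n(f)\neq s_n(g)$ for every odd $n$. For this pair, $\iota$ must have order $2$.
\end{enumerate}
\end{thm}

Thus (A) and (B) are false. The construction adapts Sunada's method for producing isospectral manifolds \cite{Sun85}.

\subsection{Strategy of the proof}
We reduce to maps over a number field. The use of Galois conjugates of periodic points together with a theorem of Zdunik goes back to Huguin \cite{Hug23}, and the use of the pair $(f,\overline f)$ for lengths to \cite{JXZ23}. Those papers compare averages of $\log\|df\|$. We look at its fluctuations.

Suppose for simplicity that $s(f)=s(g)$, and match the cycles of period $n$ that have the same multiplier. The products of matched cycles carry a Galois invariant measure on $\P^1\times\P^1$. The asymptotic variance of $\log\|df\|$ is positive, so under this measure the two coordinates have a correlation of order $1/n$. By quantitative equidistribution, the correlation must come from points lying on curves of small degree. The measure is invariant under $f\times\id$ and $\id\times g$ separately, and this shows that only finitely many curves matter, all periodic under $f\times g$.

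Pakovich's description of periodic curves then places $f$ and $g$ in a common virtually cyclic group. Counting periodic points gives a Gassmann type identity in this group, which we solve using the list of finite subgroups of $\PGL_2(\C)$.

\subsubsection{Further discussion}
Our $N$ comes from a Noetherian argument and is not explicit. Also, a twist by an arbitrary automorphism of order $2$ or $3$ usually changes the spectrum, as \eqref{eqdihedral} illustrates. We do not list all the twists that preserve it.

\subsection{Organization of the paper}
Section \ref{secequi} proves the equidistribution estimate, and Section \ref{seccurves} a finiteness result for curves. In Section \ref{seccorr} we show that matched cycles are joined by periodic curves. Section \ref{secgroup} treats maps over $\overline\Q$, and Section \ref{secproof} deduces Theorem \ref{thmmain} and its corollaries. Section \ref{secexamples} contains the examples.

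\section{Quantitative equidistribution}\label{secequi}

\subsection{Conventions}
All maps $f,g$ have degree $d$. Let $\mu_f$ be the measure of maximal entropy. The set $\Fix(f^n)$ has $d^n+O(1)$ elements, because there are finitely many parabolic cycles, each of bounded multiplicity. These sets equidistribute to $\mu_f$ \cite{Lyu83}.

The \emph{degree} of a curve in $\P^1\times\P^1$ is the larger entry of its bidegree. A \emph{periodic curve} of $(f,g)$ is an irreducible curve, neither horizontal nor vertical, which is invariant under an iterate of $f\times g$. If there is one, $f$ and $g$ are \emph{intertwined}.

\begin{lem}\label{lemintert}
Let $C$ be a periodic curve of $(f,g)$. All but finitely many periodic points $(x,y)\in C$ satisfy $|df^n(x)|=|dg^n(y)|$ for every common period $n$. If $g$ is exceptional, so is $f$.
\end{lem}
\begin{proof}
Discard the singular points of $C$ and those with a horizontal or vertical tangent. At any other periodic point, the tangent line is invariant under the differential of an iterate, which gives the equality. Every periodic point of $f$ is the first coordinate of a periodic point on $C$. Finally, a map is exceptional if and only if all but finitely many of its periodic points have the same Lyapunov exponent (\cite{Mil06}, \cite[Theorem 1.14]{JX23}).
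\end{proof}

In the rest of this section $f,g$ are defined over a number field $K\subset\C$, and ``Galois'' refers to $\mathrm{Gal}(\overline\Q/K)$. Measures denoted by $\nu$ are positive with finite support, and $|\nu|$ is the total mass. Let $\ep_D(\nu)$ be the largest $\nu$-mass of a possibly reducible curve of degree at most $D$. For a real Lipschitz function $u$, put $\|u\|=\sup|u|+\mathrm{Lip}(u)$. Constants $C$ may depend on $K$ and the maps.

\subsection{Equidistribution away from curves}
The following is a variant of a theorem of Yap \cite{Yap24}, which extends the one-dimensional result of \cite{FRL06}. We prove the form that we need. The proof combines dynamical bases as in \cite{Bak06}, Gram determinants as in \cite{BB10}, and a commutator estimate of the kind used in \cite{BD14}.

\begin{thm}\label{thmequi}
For every Galois invariant measure $\nu$ on $\Per(f)\times\Per(g)$, every $D\geq1$ and every Lipschitz function $u$,
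$$\Big|\int u\,d\nu-|\nu|\int u\,d(\mu_f\otimes\mu_g)\Big|\leq C\|u\|\big(|\nu|D^{-1/3}+\ep_D(\nu)\big).$$
\end{thm}
\begin{proof}
We may assume that $|\nu|=\|u\|=1$, that $D=d^k$ with $k\geq1$, and that $\ep:=\ep_D(\nu)\leq1/2$. Put $J=D^2$.

\emph{Step 1: a small basis.} Let $(P_j,Q_j)$ be the $j$-th iterate of a homogeneous lift of $f$ over $K$. For each place $v$ of $K$, extended to $\overline\Q$, let $G_{f,v}=\lim d^{-j}\log\|(P_j,Q_j)\|_v$. The function $G_{f,v}-\log\|\cdot\|_v$ is bounded, and is zero for almost all $v$. The $D$ forms
$$\prod_{j=0}^{k-1}P_j^{a_j}Q_j^{d-1-a_j},\qquad0\leq a_j\leq d-1,$$
have degree $D-1$. They are linearly independent, since the products $\prod_j(f^j(x))^{a_j}$ form a basis of $K(x)$ over $K(f^k(x))$. Multiplying them by the analogous forms for $g$, we get a basis $e_1,\dots,e_J$ of the space $V$ of forms of bidegree $(D-1,D-1)$. For $e\in V$ put
$$\|e(z)\|_v=|e(X,Y)|_v\exp\big(-(D-1)(G_{f,v}(X)+G_{g,v}(Y))\big),$$
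where $(X,Y)$ lifts $z$. Since $\log\|(P_j,Q_j)\|_v-d^jG_{f,v}$ is bounded independently of $j$, we have $\|e_i\|_v\leq D^{c_v}$, with $c_v$ independent of $D$ and zero for almost all $v$. Let $\Delta(z_1,\dots,z_J)=\det(e_i(z_j))$, with the induced norms. Then
\begin{equation}\label{equpper}
\log\|\Delta\|_v\leq c'_vJ\log D,\qquad c'_v=0\text{ for almost all }v.
\end{equation}

\emph{Step 2: random points.} Choose $z_1,\dots,z_J$ successively as follows. Given $z_1,\dots,z_{j-1}$, the forms in $V\otimes\overline\Q$ vanishing at these points make up a nonzero space. Their common zero set has $\nu$-mass at most $\ep$. Draw $z_j$ from $\nu$ conditioned on the complement of this set. Then $\Delta(z_1,\dots,z_J)\neq0$, the law of $(z_1,\dots,z_J)$ is Galois invariant, and
\begin{equation}\label{eqtv}
\Big|\E\,u(z_j)-\int u\,d\nu\Big|\leq2\ep.
\end{equation}
Periodic points have canonical height zero, so the product formula gives $\sum_v[K_v:\Q_v]\,\E\log\|\Delta\|_v=0$. From now on we drop the index $v$ at the place given by $K\subset\C$. Using \eqref{equpper} at the other places, we find
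\begin{equation}\label{eqlower}
\E\log\|\Delta\|\geq-CJ\log D.
\end{equation}

\emph{Step 3: Gram determinants.} Regard forms, and also $u$, as functions on $S^3\times S^3\subset\C^2\times\C^2$. Let $m$ be the invariant probability measure there. For $0\leq t\leq D$ put
$$m_t=e^{tu-2(D-1)(G_f+G_g)}m,\qquad Z(t)=\int|\Delta|^2\,dm_t^{\otimes J}.$$
Then $Z(t)$ is $J!$ times the Gram determinant of the $e_i$ in $L^2(m_t)$. Let $\Pi=\Pi_t$ be the orthogonal projection onto $V$. Differentiating the determinant gives
$$(\log Z)'=\tr(\Pi u),\qquad(\log Z)''=\tr(\Pi u^2)-\tr(\Pi u\Pi u)=\tfrac12\|[\Pi,u]\|_2^2,$$
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

We claim that $(\log Z)''\leq CD$. Let $\Pi^+$ be the projection onto the forms of bidegree $(D,D-1)$. For the coordinates $X_0,X_1$ put $R_i=\Pi^+X_i-X_i\Pi$. Since $\Pi^+X_i\Pi=X_i\Pi$ and $|X_0|^2+|X_1|^2=1$,
$$\sum_i\|R_i\|_2^2=\sum_i\big(\|\Pi^+X_i\|_2^2-\|X_i\Pi\|_2^2\big)=\tr\,\Pi^+-\tr\,\Pi=D.$$
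Hence $[\Pi,\overline X_jX_i]=\overline X_jR_i-R_j^*X_i$ has norm at most $2\sqrt D$. The same holds for $\overline Y_jY_i$. These eight functions $w$ embed $\P^1\times\P^1$ smoothly in Euclidean space, so $|u(z)-u(z')|^2\leq C\sum_w|w(z)-w(z')|^2$. The kernel of $[\Pi,u]$ is that of $\Pi$ multiplied by $u(z')-u(z)$. The claim follows.

Put $\beta(u)=\tr(\Pi_0u)/J$, which does not depend on $\nu$. The claim and \eqref{equpper} give
$$\log Z(t)\leq CJ\log D+tJ\beta(u)+Ct^2D.$$
Green functions are H\"older continuous \cite{DS10}. So in a chart, the logarithm of the weight of $m_t$ has bounded oscillation on balls of radius $D^{-C}$. The submean inequality gives $\|e(z)\|^2e^{tu(z)}\leq D^{C}\int|e|^2dm_t$ for all $e\in V\otimes\C$. Applying this to each variable of $\Delta$, we obtain
$$2\log\|\Delta\|+t\sum_ju(z_j)\leq CJ\log D+tJ\beta(u)+Ct^2D.$$

\emph{Step 4: conclusion.} Take expectations, with $t=\sqrt D$, for $u$ and for $-u$. By \eqref{eqtv} and \eqref{eqlower},
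$$\Big|\int u\,d\nu-\beta(u)\Big|\leq CD^{-1/2}\log D+2\ep.$$
This applies in particular to the uniform probability measure on $\Fix(f^r)\times\Fix(g^r)$. Letting $r\to\infty$ shows that $\beta(u)$ is within $CD^{-1/2}\log D$ of $\int u\,d(\mu_f\otimes\mu_g)$.
\end{proof}

\begin{cor}\label{corone}
Let $\nu$ be a Galois invariant measure on $\Per(f)$ with $|\nu|\leq2$ and atoms of mass at most $d^{-n}$. Then $|\int u\,d\nu-|\nu|\int u\,d\mu_f|\leq C\|u\|d^{-n/4}$.
\end{cor}
\begin{proof}
Take the product of $\nu$ with the uniform probability measure on $\Fix(g^r)$. As $r\to\infty$, only vertical lines contribute to $\ep_D$, so $\limsup\ep_D\leq Dd^{-n}$. Choose $D=d^{3n/4}$.
\end{proof}

\subsection{The logarithmic derivative}
Let $\phi_f=\log\|df\|$, computed in the spherical metric, and $\phi_f^M=\max\{\phi_f,-M\}$ for $M\geq0$. Then $\|\phi_f^M\|\leq Ce^M$. The $\mu_f$-mass of a disk is bounded by a power of its radius, so there is $a\in(0,1]$ with
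\begin{equation}\label{eqtail}
\int(\phi_f^M-\phi_f)\,d\mu_f\leq Ce^{-aM}.
\end{equation}
We use one value of $a$ for the finitely many maps under consideration, and put
$$A=3/a,\qquad c=a/6,\qquad\phi_{f,n}=\phi_f^{A\log n},\qquad S_{f,n}=\sum_{j=0}^{n-1}\phi_{f,n}\circ f^j.$$
Note that $|\phi_{f,n}|=O(\log n)$.

\begin{lem}\label{lemtrunc}
Let $\nu$ be as in Corollary \ref{corone}, $f$-invariant and supported on $\Fix(f^n)$. Then $S_{f,n}=\log|df^n|$ outside a set of $\nu$-mass $O(n^{-2})$.
\end{lem}
\begin{proof}
For $M=A\log n$, the indicator of $\{\phi_f<-M\}$ is at most $\phi_f^{M-1}-\phi_f^M$. By Corollary \ref{corone} and \eqref{eqtail}, this set has mass $O(n^{-3})$. Take the union of its first $n$ preimages.
\end{proof}

\begin{lem}\label{lemsing}
Fix a Lipschitz function $b$ with $\int b\,d\mu_f=0$. Let $\nu$ be a Galois invariant measure on $\Per(f)\times\Per(g)$ with $|\nu|\leq2$, whose second marginal has atoms of mass at most $d^{-n}$. For all $D\geq1$,
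$$\Big|\int b(x)\phi_{g,n}(y)\,d\nu\Big|\leq C|\nu|D^{-c}+Cn^A\big(\ep_D(\nu)+d^{-n/4}\big).$$
\end{lem}
\begin{proof}
Let $M=\min\{\frac16\log D,A\log n\}$. Theorem \ref{thmequi} bounds the integral of $b(x)\phi_g^M(y)$ by $C|\nu|D^{-1/6}+Cn^A\ep_D(\nu)$. The difference $\phi_g^M-\phi_{g,n}$ is nonnegative, and vanishes unless $M=\frac16\log D$. By Corollary \ref{corone} and \eqref{eqtail}, its integral is at most $C|\nu|D^{-c}+Cn^Ad^{-n/4}$.
\end{proof}

\section{Curves of bounded degree}\label{seccurves}
The next result is in the spirit of Pakovich's finiteness theorems for invariant curves \cite[Section 6]{Pak23}.

\begin{pro}\label{profinite}
Let $f$ be non-exceptional and $B\geq1$. There are an integer $m_0$ and a finite set $\sS$ of curves with the following property. Let $C$ be irreducible, neither horizontal nor vertical, and let $C'=(f\times g)^m(C)$ with $m\geq m_0$. If $C$ and $C'$ have degree at most $B$, then $C'\in\sS$.
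\end{pro}
\begin{proof}
For a nonconstant map $h$ of compact Riemann surfaces, put $r_h(p)=1-\#h^{-1}(p)/\deg h$. Then
\begin{equation}\label{eqcomp}
r_{h_1\circ h_2}(p)=r_{h_1}(p)+\frac1{\deg h_1}\sum_{h_1(q)=p}r_{h_2}(q).
\end{equation}
So $r_{f^m}$ increases to a function $r$ on $\P^1$, and $\sum_pr(p)=2$ by Riemann--Hurwitz. In particular $\{r\geq\delta\}$ is finite for every $\delta>0$.

Let $S,S'$ be the normalizations of $C,C'$, with coordinates $(X,Y)$ and $(X',Y')$. Let $W:S\to S'$ be the induced map. For $0\leq i\leq m$, let $S_i$ be the curve whose function field is generated over $\C(S')$ by $f^{m-i}\circ X$. Denote this function on $S_i$ by $X_i$, and let $W_i:S\to S_i$ be the natural map. Thus $S_0=S'$ and $\deg X_i\leq\deg X'\leq B$. For $i<j$, the map $S_j\to S_i$ has degree between $d^{j-i}/B$ and $d^{j-i}$.

The genus of $S$ is at most $B^2$, so $\sum_qr_X(q)\leq2+2B^2$. Applying \eqref{eqcomp} to both sides of $X_i\circ W_i=f^{m-i}\circ X$ gives
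\begin{equation}\label{eqram}
r_{X_i}(p)+\frac1B\sum_{X_i(q)=p}r_{W_i}(q)\leq r(p)+(2+2B^2)d^{i-m}.
\end{equation}
Put $\Sigma=\{r\geq1/(4B)\}$. When $m-i$ is large, $\Sigma$ contains the critical values of $X_i$, and also $X_i(q)$ whenever $r_{W_i}(q)\geq1/2$.

Consider connected covers of $\P^1$ of degree at most $B$, unramified outside $\Sigma$, with a marked subset of the preimage of $\Sigma$. They fall into a finite number $R$ of isomorphism classes. Choose $I$ with $d^{I-R}>B$, and put $T=\{q\in S':r_W(q)\geq d^{-I}\}$.

We claim that $\#T\geq3$ for large $m$. Suppose not. The map $S_I\to S'$ has degree between $2$ and $d^I$, so by \eqref{eqcomp} it is unramified outside $T$. There are two cases.
\begin{itemize}
\item If $S'$ is rational, then $\#T=2$ and $S_I\to S'$ is a power map in suitable coordinates. For $i\leq R$, the preimage $T_i\subset S_i$ of $T$ consists of two points. The map $S_I\to S_i$ has degree at least $2$ and is totally ramified over them. Hence $X_i(T_i)\subset\Sigma$.
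\item If $S'$ is not rational, then $S_0,\dots,S_R$ have genus one, since $\deg W_i$ is large and the genus of $S$ is bounded. In this case put $T_i=\emptyset$.
\end{itemize}
In both cases two of the triples $(S_i,X_i,T_i)$, $0\leq i\leq R$, are isomorphic, say for $i<j$. We get a self-map $h$ of $S_j$ with $X_j\circ h=f^{j-i}\circ X_j$. Either $S_j$ has genus one, or $h$ is conjugate to a power map. So $f$ is exceptional, a contradiction.

Choose distinct $q_1,q_2,q_3\in T$. For large $m$, \eqref{eqram} with $i=0$ confines the critical values of $X'$ and the points $X'(q_l)$ to a finite set independent of $C$ and $m$. The same argument applies to $Y'$. Thus $(S',X',q_1,q_2,q_3)$ and $(S',Y',q_1,q_2,q_3)$ each lie in finitely many isomorphism classes. Only finitely many automorphisms of $S'$ fix three given points, so there are finitely many possibilities for $C'$.
\end{proof}

\section{Correlations of multipliers}\label{seccorr}
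In this section all maps are defined over a number field $K\subset\C$.

\subsection{The correlation of a map with itself}
Let $f$ be non-exceptional, $\mu=\mu_f$ and $\phi=\phi_f$.

\begin{lem}\label{lemtest}
There is a Lipschitz function $b$ with $\int b\,d\mu=0$ such that
$$\kappa:=\sum_{j\geq0}\int b\cdot(\phi\circ f^j)\,d\mu+\sum_{j\geq1}\int(b\circ f^j)\cdot\phi\,d\mu$$
converges and is positive.
\end{lem}
\begin{proof}
Let $u$ be $\phi$ or some $\phi^M$. Then $dd^cu$ is bounded below by a fixed smooth form, so its total variation is bounded uniformly in $M$. Hence $dd^c(d^{-j}f^j_*u)$ has total variation $O(d^{-j})$. As $\mu$ has H\"older potential, $\|d^{-j}f^j_*u-\int u\,d\mu\|_{L^2(\mu)}=O(d^{-j})$; see \cite{DS10}.

So for $b=\phi^M-\int\phi^Md\mu$, the terms of both series are $O(d^{-j})$ uniformly in $M$. As $M\to\infty$, the sum tends to the asymptotic variance of $\phi$. This variance is nonnegative, and vanishes only if $\phi-\int\phi\,d\mu=w\circ f-w$ for some $w\in L^2(\mu)$. By Zdunik's theorem (\cite{Zdu90}; see also \cite[Section 7.7]{JX23}), such an identity forces $f$ to be exceptional. It suffices to take $M$ large.
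\end{proof}

Fix such a function $b$.

\begin{lem}\label{lemself}
Let $\nu$ be a Galois invariant and $f$-invariant measure on $\Fix(f^n)$, with atoms of mass at most $d^{-n}$. Then, uniformly in $\nu$ as $n\to\infty$,
$$\int b\,S_{f,n}\,d\nu=\kappa|\nu|+o(1).$$
\end{lem}
\begin{proof}
Since $f$ permutes $\Fix(f^n)$, the integral is the sum over $-n/2<j\leq n/2$ of $I_j=\int b\cdot(\phi_{f,n}\circ f^j)\,d\nu$. For $j<0$ we may write $I_j=\int(b\circ f^{|j|})\phi_{f,n}\,d\nu$. For fixed $j$, Corollary \ref{corone} shows that $I_j$ is $|\nu|$ times the corresponding term of $\kappa$, up to $o(1)$.

For $j\neq0$, the measure $(\id,f^j)_*\nu$ lies on the graph of $f^{|j|}$ or on its transpose. This is an irreducible curve of degree $d^{|j|}$. A curve of degree at most $D=d^{|j|/4}$ meets it in at most $2d^{5n/8}$ points, so $\ep_D\leq2d^{-3n/8}$. Lemma \ref{lemsing} gives $|I_j|\leq Cd^{-c|j|/4}+Cn^Ad^{-n/4}$, which controls the tails of the sum.
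\end{proof}

\subsection{The correlation between two maps}
An \emph{$n$-joining} of $f$ and $g$ is a Galois invariant measure on $\Fix(f^n)\times\Fix(g^n)$ which is invariant under both $f\times\id$ and $\id\times g$, and whose marginals have atoms of mass at most $d^{-n}$. Its total mass is at most $2$.

\begin{pro}\label{prodecorr}
Let $f,b$ be as above, let $g$ be arbitrary, and let $\eta>0$. There is a finite Galois invariant set $\sF$ of periodic curves of $(f,g)$ such that, for all large $n$, every $n$-joining $\nu$ giving no mass to the curves of $\sF$ satisfies
$$\Big|\int b(x)S_{g,n}(y)\,d\nu\Big|\leq\eta.$$
\end{pro}
\begin{proof}
Let $B=2^{k_0}$, where $k_0\geq1$ will be chosen in terms of $\eta$. Take $m_0$ and $\sS$ from Proposition \ref{profinite}. Let $\sF$ consist of the periodic curves in $\sS$ and their Galois conjugates. By invariance, the integral equals $n\int b(x)\phi_{g,n}(y)\,d\nu$.

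\emph{Step 1: heavy curves.} Put $D_0=n^{2/c}$. Call an irreducible curve \emph{heavy} if it has degree at most $D_0$ and mass at least $d^{-n/10}$. Horizontal lines, vertical lines and members of $\sF$ are not heavy. Two distinct heavy curves meet in a set of mass at most $2D_0^2d^{-n}$. If there were $\lceil3d^{n/10}\rceil$ heavy curves, their union would have mass at least $3-o(1)$. So there are at most $3d^{n/10}$ of them.

Let $\ell=\lfloor n/10\rfloor$ and $\mathcal B=\{f^i\times g^j:0\leq i,j<\ell\}$. Let $Z$ be the union of the curves $s^{-1}(C)$, for $s\in\mathcal B$ and $C$ heavy. Its degree is at most $n^{O(1)}d^{n/5}$, so it has at most $n^{O(1)}d^{2n/5}$ singular points. Remove from $\nu$ each product of two cycles that contains one of these points. The mass removed is at most $n^{O(1)}d^{-3n/5}$, which changes our integral by $o(1)$. We may thus assume that the support of $\nu$ avoids the singular points of $Z$, keeping the same list of heavy curves. The new measure is still an $n$-joining.

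A point $z$ of the support now lies on at most one heavy curve. Let $\delta(z)$ be the degree of this curve, or $\infty$ if there is none. The function $\delta$ is Galois invariant. If $s\in\mathcal B$ and $s(z)$ lies on a heavy curve $C$, then $C=s(C_z)$, where $C_z$ is the unique component of $Z$ through $z$.

\emph{Step 2: the mass of the heavy curves.} For an irreducible curve, consider the ratio of the degrees of its two coordinate functions. Taking the image under $f^i\times g^j$ multiplies this ratio by $d^{i-j}$. For a heavy curve of degree at most $D$, it lies in $[1/D,D]$. So for fixed $z$, the elements $s\in\mathcal B$ with $\delta(s(z))\leq D$ lie on at most $2\log_dD+1$ diagonals $\{i-j=\text{constant}\}$. Averaging over $\mathcal B$, we get
\begin{equation}\label{eqstrip}
\nu(\delta\leq D)\leq2(2\log_dD+1)/\ell.
\end{equation}

For $D=B$ we can do better. On a given diagonal, the heavy curves of degree at most $B$ that occur are forward images of the first one under $f\times g$. All but $m_0$ of them belong to $\sS$. Those in $\sS$ are pairwise distinct, since a repeated one would be periodic and hence in $\sF$. So each diagonal contributes at most $m_0+\#\sS$ elements, and
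\begin{equation}\label{eqlow}
\nu(\delta\leq B)=O_B(n^{-2}).
\end{equation}

\emph{Step 3: summation.} By \eqref{eqlow}, the set $\{\delta\leq B\}$ contributes $O_B(n^{-1}\log n)$ to our integral. For $B\leq2^k<D_0$, let $\nu_k$ be the restriction of $\nu$ to $\{2^k<\delta\leq2^{k+1}\}$. Let $\nu_\infty$ be its restriction to $\{\delta=\infty\}$. Heavy curves of degree at most $2^k$ have no $\nu_k$-mass, and a curve of degree at most $D_0$ has at most $2D_0$ components. Hence $\ep_{2^k}(\nu_k)\leq2D_0d^{-n/10}$, and likewise $\ep_{D_0}(\nu_\infty)\leq2D_0d^{-n/10}$. Also $n|\nu_k|\leq Ck$ by \eqref{eqstrip}. Lemma \ref{lemsing} now gives
$$\Big|\int b(x)S_{g,n}(y)\,d\nu\Big|\leq C\sum_{k\geq k_0}k2^{-ck}+CnD_0^{-c}+o(1),$$
with $C$ independent of $k_0$. Since $nD_0^{-c}=1/n$, it remains to choose $k_0$ large.
\end{proof}

\subsection{Matched cycles}\label{subsecmatch}
Let $\mathcal W_n\subset\Rat_d^4$ be the set of quadruples $(f_1,f_2,f_3,f_4)$ for which the multisets $s_n(f_i)$ can be enumerated as $(\la_{i,l})_l$ so that
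\begin{equation}\label{eqprod}
\la_{1,l}\la_{2,l}=\la_{3,l}\la_{4,l}\qquad\text{for all }l.
\end{equation}
This set is Zariski closed and defined over $\Q$, because the quotient by a symmetric group is a finite morphism. Put $\mathcal W=\bigcap_n\mathcal W_n$.

Let $\dagger$ denote either complex conjugation or the identity of $\C$. Until the end of Section \ref{secgroup} we make the following assumption:
\begin{equation}\label{eqass}
\begin{gathered}
f,g\in\Rat_d(\overline\Q),\qquad f\text{ is non-exceptional},\\
(f_1,f_2,f_3,f_4):=(f,f^\dagger,g,g^\dagger)\in\mathcal W.
\end{gathered}
\end{equation}
Choose $K$ containing the coefficients of the four maps. An enumeration as in \eqref{eqprod} yields $d^n+1$ quadruples of fixed points $(x_1,x_2,x_3,x_4)$. Discard the $O(1)$ quadruples containing a multiple fixed point, and give each other one the mass $d^{-n}$. Average over the Galois group and over the action of $(\Z/n)^4$ given by the four maps. We obtain a measure $\nu_n$ whose support still satisfies \eqref{eqprod}. Its $i$-th marginal has atoms of mass at most $d^{-n}$, and differs from the uniform probability measure on $\Fix(f_i^n)$ by $O(d^{-n})$ in total variation.

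Given a finite set $\sF_{ij}$ of periodic curves of $(f_i,f_j)$, say that $x_i$ and $x_j$ are \emph{linked} if the product of their cycles meets one of these curves.

\begin{pro}\label{promatch}
The map $g$ is non-exceptional. For every $\eta>0$ there are finite sets $\sF_{ij}$ of periodic curves, for $i\in\{1,2\}$ and $j\in\{3,4\}$, with the following property. For large $n$, outside a set of $\nu_n$-mass at most $\eta$, either both pairs $(x_1,x_3)$, $(x_2,x_4)$ are linked, or both pairs $(x_1,x_4)$, $(x_2,x_3)$ are linked.
\end{pro}
\begin{proof}
Take $b,\kappa$ for $f_1$, and let $\eta'>0$. Let $\sF_{12},\sF_{13},\sF_{14}$ be given by Proposition \ref{prodecorr} for $\eta'$. Restrict $\nu_n$ to the quadruples in which $x_1$ is linked neither to $x_3$ nor to $x_4$. Write this restriction as $\nu'+\nu''$, where $x_1$ is linked to $x_2$ on the support of $\nu'$ and not on that of $\nu''$. The two-dimensional marginals of $\nu'$ and $\nu''$ are $n$-joinings.

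Put $A_i=S_{f_i,n}(x_i)$. By \eqref{eqprod} and Lemmas \ref{lemtrunc} and \ref{lemintert}, outside a set of mass $O(n^{-2})$ we have $A_1+A_2=A_3+A_4$, and also $A_1=A_2$ on the support of $\nu'$. Since $A_i=O(n\log n)$, it follows that
$$2\int bA_1\,d\nu'+\int bA_1\,d\nu''=-\int bA_2\,d\nu''+\int b(A_3+A_4)\,d(\nu'+\nu'')+o(1),$$
where $b=b(x_1)$. Lemma \ref{lemself} and Proposition \ref{prodecorr} give
$$\kappa(2|\nu'|+|\nu''|)\leq3\eta'+o(1).$$
So $x_1$ is linked to $x_3$ or $x_4$ outside a set of arbitrarily small mass. In particular $f$ is intertwined with $g$ or $g^\dagger$, and $g$ is non-exceptional by Lemma \ref{lemintert}.

The same argument now applies to $x_2,x_3,x_4$. Take the union of the resulting sets of curves. Outside a set of mass at most $\eta$, the bipartite graph of links between $\{1,2\}$ and $\{3,4\}$ has no isolated vertex. Such a graph contains a perfect matching.
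\end{proof}

\section{Frobenius classes and twists}\label{secgroup}
The goal of this section is the following.

\begin{thm}\label{thmalg}
Under \eqref{eqass}, there are $f'\sim f$ and a M\"obius transformation $\iota$ of order at most $3$ commuting with $f'$, such that $g$ or $g^\dagger$ is equivalent to $\iota\circ f'$. If $f$ is a polynomial or is not a generalized Latt\`es map, one can take $\iota=\id$.
\end{thm}

\subsection{Inverting the dynamics}
We use three results of Pakovich.
\begin{itemize}
\item[(P1)] Every non-exceptional map has the form $F/H$ as in \eqref{eqquot}, where $F$ is not a generalized Latt\`es map. The iterates of $F$ are then neither generalized Latt\`es nor exceptional \cite[Section 2.3 and Theorem 4.14]{Pak23}.
\item[(P2)] Suppose that $F_1,F_2$ are not generalized Latt\`es maps, and that $C$ is an irreducible $F_1\times F_2$-invariant curve, neither horizontal nor vertical. Then $C$ has a rational parametrization $(X_1,X_2)$, and there are rational maps $R,Y_1,Y_2$ and $l\geq0$ with $F_i\circ X_i=X_i\circ R$ and $Y_i\circ X_i=R^l$ \cite[Theorem 1.1]{Pak23}.
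\item[(P3)] If $F$ is non-exceptional, there are finitely many maps $U_i$ such that every nonconstant rational map commuting with $F$ has the form $U_i\circ F^k$ \cite[Theorem 1.2]{Pak20b}.
\end{itemize}

It is convenient to use difference fields, as in \cite{MS14}. For a rational map $F$, let $E_F$ be the direct limit of $\C(t)$ under $t\mapsto F(t)$. It has an automorphism $\sigma_F$ with $\sigma_Ft=F(t)$, and $E_F=\bigcup_j\sigma_F^{-j}\C(t)$. By L\"uroth's theorem, every finitely generated subfield strictly containing $\C$ is rational. All field maps below are $\C$-linear.

\begin{lem}\label{lemequiv}
If $(E_f,\sigma_f)\simeq(E_g,\sigma_g)$, then $f\sim g$.
\end{lem}
\begin{proof}
Identify the two fields, and let $M,M'$ be the two copies of $\C(t)$. After applying a power of $\sigma$ to $M'$, we have $\sigma^lM\subset M'\subset M$ for some $l$. The composita $M_j=M'\cdot\sigma^jM$ are rational, say $M_j=\C(t_j)$. They satisfy $M_0=M$, $M_l=M'$ and $\sigma M_j\subset M_{j+1}\subset M_j$. Write $t_{j+1}=V(t_j)$ and $\sigma t_j=U(t_{j+1})$. Then $\sigma$ acts on $M_j$ by $U\circ V$ and on $M_{j+1}$ by $V\circ U$.
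\end{proof}

Write $f_i=F_i/H_i$ as in (P1), with quotient map $\theta_i$. Take $H_1=1$ if $f$ is not a generalized Latt\`es map. Choose the data for $f_2,f_4$ by applying $\dagger$ to those for $f_1,f_3$. Put $(E_i,\sigma_i)=(E_{F_i},\sigma_{F_i})$, with generator $t_i$, and let $\xi_i=\theta_i(t_i)$.

Since $\alpha$ in \eqref{eqquot} is bijective, the action of $H_i$ on $\C(t_i)$ extends to $E_i$ and is normalized by $\sigma_i$. The fixed field is $\bigcup_j\sigma_i^{-j}\C(\xi_i)$, so
\begin{equation}\label{eqfixed}
(E_i^{H_i},\sigma_i)\simeq(E_{f_i},\sigma_{f_i}).
\end{equation}

Write $i\approx j$ if some isomorphism $E_j\to E_i$ conjugates $\sigma_j^m$ to $\sigma_i^m$ for some $m\geq1$. This is an equivalence relation, compatible with $\dagger$.

Let $C$ be a periodic curve of $(f_i,f_j)$. Some component of $(\theta_i\times\theta_j)^{-1}(C)$ is invariant under an iterate $F_i^m\times F_j^m$. Apply (P2) to it. Each of the two parametrizing functions identifies $(E_i,\sigma_i^m)$, respectively $(E_j,\sigma_j^m)$, with $(E_R,\sigma_R)$; surjectivity follows from the existence of $Y_1,Y_2$. We obtain an isomorphism $\gamma_C:E_j\to E_i$ witnessing $i\approx j$, such that $(\xi_i,\gamma_C\xi_j)$ is a generic point of $C$.

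\subsection{A Gassmann identity}
Fix $\eta<1/(2|H_1||H_3|)$, and take the sets $\sF_{ij}$ of Proposition \ref{promatch}. After exchanging $g$ and $g^\dagger$ if necessary, we have $1\approx3$, and hence $2\approx4$. We first assume that $1\approx2$, so that all four indices are related. The other case is treated at the end of this subsection.

Identify all the $E_i$ with one field $E$ so that, for a sufficiently divisible $m$, the automorphism $\zeta=\sigma_i^m$ is independent of $i$. Enlarging $m$, we may assume that $\zeta$ commutes with the groups $H_i$, and with $\gamma_C$ for every $C\in\sF_{ij}$. Let $\sG$ be the centralizer of $\zeta$ in $\mathrm{Aut}(E/\C)$.

\begin{lem}\label{lemgamma}
The torsion elements of $\sG$ form a finite normal subgroup $\Gamma$, with $\sG/\Gamma\simeq\Z$. It contains every $H_i$, and all the $\sigma_i$ lie in one coset of $\Gamma$. The group $\Gamma$ is isomorphic to a subgroup of $\PGL_2(\C)$, and is cyclic if $f$ is a polynomial.
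\end{lem}
\begin{proof}
An element $\gamma\in\sG$ is determined by $\gamma t_1$. For large $j$ we have $\zeta^j\gamma t_1=U(t_1)$, where $U$ commutes with $F_1^m$. By (P3), the central subgroup $\langle\zeta\rangle$ has finite index, say $e$. The transfer $\gamma\mapsto\gamma^e$ is then a homomorphism to $\langle\zeta\rangle$. Its kernel is finite and consists of the torsion elements. The $\sigma_i$ have the same image, because they have the same $m$-th power.

The field generated by $\Gamma t_1$ is rational, say $\C(w)$, and $\Gamma$ acts faithfully on it. It is stable under $\sigma_1$, which acts by a rational map $R$. Writing $\xi_1=P(w)$, we have $P\circ R=f\circ P$, so $R$ is non-exceptional by Lemma \ref{lemintert}. Suppose that $f$ is a polynomial. Then $P^{-1}(\infty)$ is a finite totally invariant set of $R$. As $R$ is not conjugate to a power map, this set is a single point, the only totally invariant point of $R^m$. So $\Gamma$ fixes it and is cyclic.
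\end{proof}

The group $\sG$ acts on the right on the set of places $E\to\P^1(\C)$ over $\C$. A place is the same as a backward orbit of $F_i$. Call a place \emph{periodic} if a nontrivial power of $\zeta$ fixes it. Evaluation of $t_i$ is a bijection from the periodic places onto $\Per(F_i)$. Hence evaluation of $\xi_i$ maps them onto $\Per(f_i)$, and its fibers are the $H_i$-orbits. We call the periodic places over $x\in\Per(f_i)$ the \emph{lifts} of $x$.

A nontrivial element of $\Gamma$ acts on $w$ by a M\"obius transformation, so it fixes at most two periodic places. We disregard the finitely many periodic places with nontrivial stabilizer in $\Gamma$, together with their images.

Let $x\in\Fix(f_i^n)$ and let $p$ be a lift. Then $p\sigma_i^n$ is another lift, so some $\tau\in\sigma_i^nH_i$ fixes $p$. This $\tau$ is the only element of the coset $\sigma_1^n\Gamma$ that fixes $p$. Its conjugacy class in $\sG$ therefore depends only on $n$ and the $\sG$-orbit of $p$. We denote it by $\Fr(x)$ and call it the \emph{Frobenius class} of $x$.

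\begin{lem}\label{lemlinked}
If $x\in\Fix(f_i^n)$ and $y\in\Fix(f_j^n)$ are linked, then $\Fr(x)=\Fr(y)$.
\end{lem}
\begin{proof}
Moving a point along its cycle does not change the $\sG$-orbit of its lifts. So we may assume that $(x,y)\in C$ with $C\in\sF_{ij}$. For large $l$, the field $\zeta^{-l}\C(t_1)$ contains $\xi_i$ and $\gamma_C\xi_j$. This gives a finite surjection $\P^1\to C$ which semiconjugates $F_1^m$ to $f_i^m\times f_j^m$. The periodic point $(x,y)$ has a periodic preimage, which defines a periodic place $p$. Then $p$ lifts $x$ and $p\gamma_C$ lifts $y$.
\end{proof}

For a conjugation invariant subset $\fc\subset\sG$ and $n\geq0$, put
$$\chi_i(n,\fc)=\#(\fc\cap\sigma_i^nH_i)/|H_i|.$$

\begin{pro}\label{progassmann}
For all $n$ and $\fc$ we have $\chi_1+\chi_2=\chi_3+\chi_4$.
\end{pro}
\begin{proof}
Each $\tau\in\sigma_i^nH_i$ acts on $\C(t_i)$ by a rational map of degree $d^n$, and for $n\geq1$ this map shares an iterate with $F_i$. Its multiple fixed points are therefore parabolic points of $F_i$, of bounded multiplicity. So it has $d^n+O(1)$ distinct fixed points, and these correspond bijectively to the periodic places fixed by $\tau$. Each $x$ has $|H_i|$ lifts. Thus
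$$\#\{x\in\Fix(f_i^n):\Fr(x)\subset\fc\}=\chi_i(n,\fc)\,d^n+O(1),$$
uniformly in $\fc$. By Proposition \ref{promatch} and Lemma \ref{lemlinked},
$$|\chi_1+\chi_2-\chi_3-\chi_4|\leq2\eta+o(1)\qquad(n\to\infty).$$
The left side is an integer multiple of $1/(|H_1||H_3|)$, so it vanishes for large $n$. Finally $\chi_i(n+m,\zeta\fc)=\chi_i(n,\fc)$, which gives the result for all $n$.
\end{proof}

If $1\not\approx2$, then $1\not\approx4$ and $\sF_{14}$ is empty. So $x_1$ and $x_3$ are linked outside a set of mass at most $\eta$. The same construction, with the indices $1$ and $3$ only, gives $\chi_1=\chi_3$. In this case we let the indices $2$ and $4$ denote second copies of the data indexed by $1$ and $3$. Proposition \ref{progassmann} then holds as stated.

\subsection{Solving the identity}
Recall that a finite subgroup of $\PGL_2(\C)$ is cyclic, dihedral, or one of $A_4,S_4,A_5$. Its isomorphism type is determined by its order and the largest order of an element.

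\begin{lem}\label{lemgroup}
There are $i\in\{1,2\}$ and $j\in\{3,4\}$ such that, after conjugating $(H_j,\sigma_j)$ in $\sG$, we have $H_j=H_i=:H$ and $\sigma_j=\iota\sigma_i$ in $N_{\sG}(H)/H$. Here $\iota\in N_\Gamma(H)/H$ has order at most $3$ and commutes with $\sigma_i$. If $H_1=1$ or $\Gamma$ is cyclic, one can take $\iota=1$.
\end{lem}
\begin{proof}
By construction $H_1\simeq H_2$ and $H_3\simeq H_4$. Apply Proposition \ref{progassmann} with $n=0$, taking for $\fc$ the set of elements of a given order. It shows that all four groups are isomorphic.

Call a subgroup $H\subset\Gamma$ \emph{canonical} in each of the following cases: $H=1$; $\Gamma$ is cyclic; $\Gamma$ is dihedral of order at least $6$ and $H$ lies in its cyclic subgroup of index two; $\Gamma=S_4$ and $H$ is the normal Klein subgroup. Canonical subgroups are characteristic, and two of the same order coincide.

If all the $H_i$ are canonical, they equal one normal subgroup $H$ of $\sG$. Take $n=1$ and let $\fc$ be the class of $\sigma_3$. Then $\sigma_3$ is conjugate to an element of $\sigma_1H$ or $\sigma_2H$, and we can take $\iota=1$. This covers the last sentence of the lemma.

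Otherwise, by symmetry, assume that $H=H_3$ is not canonical. There is $h\in H$ such that every subgroup of $\Gamma$ isomorphic to $H$ and containing $h$ is conjugate to $H$. Indeed:
\begin{itemize}
\item if $H$ is cyclic, take a generator;
\item if $H$ is not cyclic and $\Gamma$ is dihedral of order at least $6$, take a reflection, which together with $|H|$ determines $H$;
\item if $H$ is a non-normal Klein subgroup of $S_4$, take a transposition;
\item in the remaining cases, all subgroups isomorphic to $H$ are conjugate.
\end{itemize}
Take $n=0$ and let $\fc$ be the class of $h$. Then some $\sG$-conjugate of $H_1$ or $H_2$ contains $h$. After conjugation, we may assume that $H=H_i$ with $i\in\{1,2\}$. Now $\sigma_3=\iota\sigma_i$ for some $\iota$ in $Q=N_\Gamma(H)/H$.

If $\Gamma$ is dihedral, then $|Q|\leq2$. Inspecting the subgroups of $A_4$, $S_4$ and $A_5$, we find $|Q|\leq2$ with two exceptions.

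The first is a Klein subgroup of $A_4$ or $A_5$, where $|Q|=3$. Either $\sigma_i$ centralizes $Q$, or it inverts $Q$. In the latter case $q\sigma_iq^{-1}=q^2\sigma_i$ for all $q\in Q$, so a further conjugation gives $\iota=1$.

The second is the subgroup of $S_4$ generated by a double transposition, where $Q\simeq(\Z/2)^2$. Every automorphism of $S_4$ is inner, so $\sigma_i$ acts on the abelian group $Q$ as an element of $N_\Gamma(H)$, that is, trivially.

When $|Q|\leq2$, the element $\iota$ automatically commutes with $\sigma_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmalg}]
Take $i,j,H,\iota$ from Lemma \ref{lemgroup}. The subfield of $E^H$ generated by the $\iota$-orbit of $\xi_i$ is rational and stable under $\sigma_i$ and $\iota$. On it, $\sigma_i$ acts by a rational map $f'$, and $\iota$ by a M\"obius transformation commuting with $f'$. We have
$$(E^H,\sigma_i)\simeq(E_{f'},\sigma_{f'}),\qquad(E^H,\iota\sigma_i)\simeq(E_{\iota\circ f'},\sigma_{\iota\circ f'}).$$
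By \eqref{eqfixed} and Lemma \ref{lemequiv}, $f_i\sim f'$ and $f_j\sim\iota\circ f'$. If $f_i=f^\dagger$, apply $\dagger$ to these relations. The last assertion follows from Lemmas \ref{lemgamma} and \ref{lemgroup}.
\end{proof}

\section{Length spectrum as moduli}\label{secproof}

\subsection{Two uniform bounds}
First, the equivalence class of a non-exceptional map of degree $d$ contains at most $M(d)$ conjugacy classes. Indeed, equivalent maps have the same multiplier spectrum. By McMullen's theorem \cite{McM87} and Noetherianity, a finite part of this spectrum defines a quasi-finite morphism on the complement of the flexible Latt\`es locus in moduli space. The fibers of such a morphism have bounded size.

Second, if $F$ is non-exceptional of degree $d$ and satisfies \eqref{eqquot}, then
\begin{equation}\label{eqorder}
|H|\leq\max\{2d,60\}.
\end{equation}
Otherwise $H$ is cyclic or dihedral and contains an element $\gamma$ of order greater than $\max\{d,5\}$. Then $\gamma$ and $\alpha(\gamma)$ have the same fixed points, say $0$ and $\infty$. The sets of zeros and of poles of $F$ are $\gamma$-invariant and have at most $d$ elements. So they lie in $\{0,\infty\}$, and $F$ is conjugate to a power map, a contradiction.

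\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{thmmain}]
By Noetherianity there is $N$ with $\mathcal W=\bigcap_{n\leq N}\mathcal W_n$. If $L_n(f)=L_n(g)$ for $n\leq N$, then $(f,\overline f,g,\overline g)\in\mathcal W$. If $s_n(f)=s_n(g)$ for $n\leq N$, then $(f,f,g,g)\in\mathcal W$. So it suffices to prove Theorem \ref{thmalg} for maps with complex coefficients.

The exceptional maps of degree $d$ consist of the flexible Latt\`es locus and finitely many further conjugacy classes \cite{Mil06}. They form a constructible set defined over $\Q$. By \eqref{eqorder}, so do the non-exceptional generalized Latt\`es maps. Equivalence of non-exceptional maps is also constructible over $\Q$, since chains of length at most $M(d)$ suffice.

Hence the pairs $(f,g)$ that violate the complex version of Theorem \ref{thmalg} form a semialgebraic set defined over $\Q$, in the real and imaginary parts of the coefficients. If it were nonempty, it would contain a point with algebraic coordinates, by the Tarski--Seidenberg principle. This contradicts Theorem \ref{thmalg}.
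\end{proof}

\begin{proof}[Proof of Corollary \ref{corgeneric}]
Since $f$ is indecomposable, every map equivalent to $f$ is conjugate to it. An automorphism of $f$ permutes the fixed points and preserves their multipliers. So it fixes $d+1\geq3$ points and is the identity. Theorem \ref{thmmain} gives the first assertion.

Each of the three hypotheses is a conjugacy invariant constructible condition over $\Q$, so it remains to see that each holds generically. Exceptional maps have dimension at most one in moduli space. Compositions of maps of degrees $d_1,d_2\geq2$ depend on $2d_1+2d_2-1<2d+1$ parameters. Finally, take distinct $z_0,\dots,z_d\in\C$ and distinct nonzero $a_0,\dots,a_d$ with sum $1$. The map $z-\big(\sum_ja_j/(z-z_j)\big)^{-1}$ has degree $d$ and the distinct fixed point multipliers $1-1/a_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coruniform}]
Suppose that $f$ is non-exceptional. In Theorem \ref{thmmain} there are at most $M(d)$ choices for $f'$ up to conjugacy, and at most $\max\{2d,60\}$ for $\iota$, by \eqref{eqorder}. This leaves at most $2M(d)^2\max\{2d,60\}$ conjugacy classes for $g$. If $f$ is exceptional, so is $g$, by Theorem \ref{thmmain} with the roles reversed. Only finitely many exceptional classes of degree $d$ are not flexible Latt\`es. Take $N'$ larger than $N$ and these two bounds.
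\end{proof}

\section{Examples}\label{secexamples}
We add multisets formally, writing $[\la]$ for a single element. Let $f=F/H$, with quotient map $\theta$. A fixed point of $f^n$ that is not a critical value of $\theta$ has $|H|$ preimages. Each of them is fixed by $\gamma\circ F^n$ for exactly one $\gamma\in H$, with the same multiplier and multiplicity. Therefore
\begin{equation}\label{eqtrace}
|H|\,s_n(f)=\sum_{\gamma\in H}s_1(\gamma\circ F^n),
\end{equation}
provided that we omit the critical values of $\theta$ on the left and its critical points on the right.

\subsection{An icosahedral twist}
\begin{proof}[Proof of Theorem \ref{thmexamples} (i)]
Consider the map
$$F(z)=-\frac{z^{11}+66z^6-11z}{11z^{10}+66z^5-1}$$
of Doyle and McMullen \cite{DM89}. It commutes with the rotation group $\Gamma\simeq A_5$ of an icosahedron, and its critical points are the $20$ face centers. Having real coefficients, it commutes with the full symmetry group $\Gamma\times\Z/2$. It permutes the two fixed points of each nontrivial rotation in $\Gamma$, because another rotation exchanges them.

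Let $H\subset\Gamma$ be a Klein subgroup, and let $\rho\in N_\Gamma(H)\simeq A_4$ have order $3$. Put
$$f=(\rho\circ F)/H,\qquad g=(\rho^{-1}\circ F)/H.$$
The face centers project to five periodic critical points of $f$ and of $g$. So both maps are non-exceptional.

If $3\mid n$, then $f^n=g^n$. Suppose that $3\nmid n$. The three critical values of $\theta$ correspond to the three involutions in $H$. They are fixed by $F/H$ and permuted cyclically by $\rho$, so none is fixed by $f^n$ or $g^n$. Thus \eqref{eqtrace} holds with nothing omitted. The eight elements of $\rho H\cup\rho^{-1}H$ have order $3$, hence are conjugate in $\Gamma$. As $\Gamma$ commutes with $F$,
$$s_n(f)=s_1(\rho\circ F^n)=s_n(g).$$

Now let $\beta$ be a holomorphic or antiholomorphic automorphism of the sphere conjugating $f$ to $f$ or to $g$. The critical values of $\theta$ are the images of the edge midpoints, which are not critical values of $F$. So for both $f$ and $g$, each of these three points has one simple and five double preimages. Every other critical value has exactly one critical preimage. Hence $\beta$ preserves the three critical values of $\theta$.

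It follows that $\beta$ lifts to a conformal or anticonformal map $\tilde\beta$ normalizing $H$, with $\tilde\beta\rho F\tilde\beta^{-1}\in H\rho^{\pm1}F$. In particular $\tilde\beta$ preserves the set of face centers. Since $\Gamma$ is a maximal finite subgroup of $\PGL_2(\C)$, we get $\tilde\beta\in N_\Gamma(H)\times\Z/2$. This group commutes with $F$, and with $\rho$ modulo $H$. So $\beta$ commutes with $f$.

Thus $f$ is conjugate neither to $g$ nor to $\overline g$, and its automorphism group is $N_\Gamma(H)/H\simeq\Z/3$. The degree is prime, so equivalence coincides with conjugacy. Hence $\iota$ must have order $3$.
\end{proof}

\subsection{A dihedral twist}
\begin{proof}[Proof of Theorem \ref{thmexamples} (ii)]
For $a\neq0,\pm1$, put
$$F(z)=z^3\,\frac{1+az^8}{z^8+a}.$$
Then $F(1/z)=1/F(z)$, and $F(\omega z)=\omega^3F(z)$ whenever $\omega^8=1$. The points $\pm1$ are fixed, with multiplier $\la=(11a-5)/(a+1)$. Let $H$ be generated by $z\mapsto1/z$, so that $\theta=z+1/z$. The map $f=F/H$ is odd. Put $g=-f=(-F)/H$. For even $n$ we have $f^n=g^n$.

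Let $n$ be odd, so that $F^n(\omega z)=\omega^3F^n(z)$. Conjugation by $z\mapsto iz$ turns $F^n$ into $-F^n$. Conjugation by $z\mapsto e^{i\pi/4}z$ turns $1/F^n$ into $-1/F^n$. So the right side of \eqref{eqtrace}, before any omission, is the same for $f$ and $g$.

It remains to account for the critical points $\pm1$ of $\theta$. They are fixed by $F^n$ with multiplier $\la^n$, and by $1/F^n$ with multiplier $-\la^n$. Their images $\pm2$ are fixed by $f^n$ with multiplier $\la^{2n}$. None of these points is fixed by $-F^n$, $-1/F^n$ or $g^n$. When $\la$ is not a root of unity these fixed points are simple, and we obtain
\begin{equation}\label{eqdihedral}
s_n(f)+[\la^n]+[-\la^n]=s_n(g)+2[\la^{2n}].
\end{equation}
By continuity this holds for all $a\neq0,\pm1$.

Take $a=3/5$, so that $\la=1$. Expanding $F+1/F$ gives the formula for $f$ in the theorem. This map has a parabolic fixed point, so $f$ and $g$ are non-exceptional. For odd $n$, \eqref{eqdihedral} reads
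$$s_n(f)+[-1]=s_n(g)+[1].$$
Hence $L_n(f)=L_n(g)$ and $s_n(f)\neq s_n(g)$. In particular $f^3$ is not equivalent to $g^3=\overline g^3$, so $\iota$ must have order $2$.
\end{proof}

\end{document}
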